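\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm d}

\title[CLT for nodal domains in high dimensions]{Central Limit Theorem for the nodal domains of random spherical harmonics in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

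{\bf Abstract}
We study the number of nodal domains of a Gaussian spherical harmonic of degree $n$ on the $d$-dimensional sphere. For every fixed $d\ge30$, we prove that its variance is asymptotic to a positive multiple of $n^d$, which is the order of its mean, and that it satisfies a Central Limit Theorem. This is the behaviour that Bogomolny and Schmit predicted in dimension two, where the problem remains open. No percolation assumption is made. The proof combines a quantitative Aizenman--Kesten--Newman argument for eigenfunctions with a decorrelation inequality for adaptive explorations of a Gaussian vector.

\section{Introduction}
\label{sec:int}

The fluctuations of topological functionals of a smooth Gaussian field are fairly well understood when correlations decay quickly. Beliaev, McAuley and Muirhead \cite{BMMclt} proved a central limit theorem (CLT) for the number of excursion components. Hirsch and Lachi\`eze-Rey \cite{HLR} treated Betti numbers and obtained a functional CLT in the level, under a percolation assumption which excludes the level $0$. McAuley \cite{McA} showed that an integrable covariance suffices for the component count.

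The example which motivated much of this theory lies outside its scope. It is the number of nodal domains of a random Laplace eigenfunction. Such a field has no white-noise convolution representation, and its covariance is not square integrable in any dimension. Nevertheless, the percolation model of Bogomolny and Schmit \cite{BS} predicts, in dimension two, Gaussian fluctuations with a variance proportional to the mean. Nazarov and Sodin proved the law of large numbers \cite{NS09,NS16}, and in \cite{NS16} they pose the problem of finding an asymptotic formula for the variance.

The known estimates are far from this prediction. On the two-dimensional sphere, the variance is at least a small power of the degree \cite{NS20}. For Euclidean monochromatic waves in a box of side $R$, it is $O(R^{(3d+1)/2})$ \cite{BMMcov}, while the mean has order $R^d$. The level $0$ is special, since at many other levels the variance in the plane is at least of order $R^3$ \cite{BMMlow}. Chaos expansions give CLTs for local functionals such as the nodal length \cite{MRW}. The closest result for a non-local functional of a strongly correlated field is that of McAuley and Muirhead \cite{MM}, on the cluster count of the discrete Gaussian free field. It uses an independent noise contained in that field and the fast decay of the size of finite clusters. Neither is available for eigenfunctions.

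In this paper we solve the problem for random spherical harmonics in every dimension $d\ge30$: the variance is asymptotically proportional to the mean, and the fluctuations are Gaussian. To our knowledge, neither the order of the variance nor the limit law was known in any dimension $d\ge2$.

As in \cite{BMMcov,MM}, we express the variance through pivotal points, here the saddles at which two nodal domains merge. There are two main steps. First, we show that pivotality can be decided, with an error $k^{-\gamma}$, by examining about $k$ adaptively chosen linear functionals of the field, where $\gamma$ does not deteriorate with the dimension. This step combines the method of Aizenman, Kesten and Newman \cite{AKN}, the switching of saddles by a small noise from \cite{NS20}, and a monotone coupling of conditioned fields from \cite{BMMmon}. Second, we show that two such explorations are nearly uncorrelated once a linear term is removed. Explorations which reveal little information go back to \cite{SS}, and their likelihood ratios are used for Gaussian percolation in \cite{DM}. The linear terms add up to zero because the nodal set is unchanged when the field is multiplied by a constant. This is a form of Berry's cancellation \cite{Berry}; see also \cite{GMPPS}.

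Section \ref{sec:res} states the main theorem. Section \ref{sec:gaus} collects properties of random spherical harmonics, and Section \ref{sec:topo} contains the topological analysis. In Section \ref{sec:clt} we prove the CLT and the positivity of the limiting variance. The decorrelation estimate used there is proved in Section \ref{sec:dec}.

\section{Results}
\label{sec:res}

Fix $d\ge3$. We measure lengths in wavelengths. Thus, for $n\ge1$, let $\Sp\subset\R^{d+1}$ be the sphere of radius $\lambda=\sqrt{n(n+d-1)}$. Its volume $|\Sp|$ has order $n^d$. The spherical harmonics of degree $n$ form the space
$$V=\{h\colon\Sp\to\R\ :\ \Delta h=-h\},$$
whose dimension has order $n^{d-1}$. We equip $V$ with the scalar product
$$\langle h,h'\rangle=\frac{\dim V}{|\Sp|}\int_\Sp hh'$$
and its norm $\|\cdot\|$. The \emph{random spherical harmonic} $F=F_n$ is a standard Gaussian vector in $V$. Its law is invariant under isometries, and $F(x)\sim\mathcal N(0,1)$ for every $x$.

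\subsection{The nodal count}

Let $N_+(h)$ be the number of connected components of $\{h>0\}$. The number of nodal domains of $h$ is
$$N(h)=N_+(h)+N_+(-h).$$
By Courant's theorem, $N$ is bounded on $V$. Almost surely $\{F=0\}$ is a smooth hypersurface, and its Betti numbers $\beta_0$ and $\beta_{d-1}$ both equal $N(F)-1$. By \cite{NS16},
\begin{equation}\label{eq:mean}
\lim_{n\to\infty}n^{-d}\,\E N(F_n)\in(0,\infty).
\end{equation}

\subsection{Variance asymptotics and central limit theorem}

\begin{theorem}[CLT for the nodal count]\label{thm:main}
Let $d\ge30$. There is $\sigma_d\in(0,\infty)$ such that, as $n\to\infty$,
$$\frac{\Var\, N(F_n)}{n^d}\to\sigma_d^2\qquad\text{and}\qquad
\frac{N(F_n)-\E N(F_n)}{n^{d/2}}\Rightarrow\mathcal N(0,\sigma_d^2).$$
\end{theorem}

\subsection{Discussion of the assumption on the dimension}

Sections \ref{sec:gaus} and \ref{sec:topo} hold for all $d\ge3$. They lead to Lemma \ref{lem:topo}, which approximates pivotality with the exponent
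\begin{equation}\label{eq:gamma}
\gamma=\frac{d-1}{6d-2}.
\end{equation}
The rest of the proof needs $(d-5)\gamma>4$, and this holds exactly when $d\ge30$. A better exponent in that lemma would lower the threshold, down to $d=6$ at best. We do not expect the threshold to be sharp, but we do not prove the theorem in any dimension below $30$. In particular, the original planar prediction of \cite{BS} is not settled here. The proof does not use whether the level $0$ is subcritical, critical or supercritical for percolation.

Throughout, $n$ is larger than a constant depending on $d$. The constants $c,C$ and those implied by $\lesssim$ depend only on $d$ and on parameters declared fixed. They never depend on $n$.

\section{Properties of random spherical harmonics}
\label{sec:gaus}

\subsection{Covariance and local expansion}\label{ss:cov}

Let $K(x,y)=\E F(x)F(y)$ and $K_x=K(x,\cdot)$, so that $h(x)=\langle h,K_x\rangle$ for $h\in V$. We write $B(x,r)$ for geodesic balls. Since $h(-x)=(-1)^nh(x)$, we let $\dist(x,y)$ be the geodesic distance from $x$ to the \emph{pair} $\{y,-y\}$, and put
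$$b(x,y)=(1+\dist(x,y))^{-(d-1)/2}.$$
The kernel $K$ is a normalised Gegenbauer polynomial. By \cite[Theorems 7.32.2 and 8.1.1]{Sz} and interior elliptic estimates, for fixed $i,j$,
\begin{equation}\label{eq:decay}
|\nabla_x^i\nabla_y^jK(x,y)|\lesssim b(x,y),
\end{equation}
and in normal coordinates $K$ converges in $\mathcal C^\infty_{\rm loc}$ to $K_\infty(x-y)$. Here $K_\infty$ is the Fourier transform of the uniform probability on the unit sphere of $\R^d$. It follows that
\begin{equation}\label{eq:1-K}
1-K(x,y)\ge c\min(1,\dist(x,y))^2.
\end{equation}

The $\mathcal C^3$ norm of $F$ on a ball of radius $2$ has Gaussian tails, uniformly in $n$. By interior analytic regularity, there is a small $r_0>0$ with the following property. We have $K_z\ge1/2$ on $B(z,r_0)$. Moreover, for $h\in V$, both $h$ and $h/K_z$ extend holomorphically, in normal coordinates at $z$, to the polydisc of radius $8r_0$, and are bounded there by $C\|h\|_{L^2(B(z,1))}$. Hence their Taylor polynomials of degree $J$ at $z$ approximate them in $\mathcal C^2(B(z,2r_0))$ with an error at most
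\begin{equation}\label{eq:taylor}
C2^{-J}\|h\|_{L^2(B(z,1))}.
\end{equation}
By \emph{cells} we mean open balls of radius $r_0$ which cover $\Sp$ with bounded multiplicity.

The stabiliser of $y\in\Sp$ is a copy of $O(d)$. Under its action, $V$ splits into inequivalent irreducible spaces $V_j^y$, $0\le j\le n$, of dimension $d_j\asymp(j+1)^{d-2}$. The elements of $V^y_j$ are the products of one radial function with the spherical harmonics of degree $j$ in the angular variable. Let $E_j^y$ be the orthogonal projection on $V_j^y$.

Fix a point $o\in\Sp$, and for each $j$ an orthonormal basis $(Y_{j,i})_i$ of the harmonic polynomials on $\R^d$ that are homogeneous of degree $j$. Let $a_{j,i}$ be the derivative $Y_{j,i}(\partial)F(o)$, in normal coordinates, normalised to have variance $1$. These are orthonormal coordinates of $E_j^oF$. By the convergence of $K$, the normalising constants have positive limits, and the functions $e_{j,i}=\E(a_{j,i}F(\cdot))$ converge in $\mathcal C^\infty_{\rm loc}$ to functions $e_{j,i}^\infty$ with $\sum_{j,i}e^\infty_{j,i}(x)e^\infty_{j,i}(y)=K_\infty(x-y)$. Thus, for fixed $R$,
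\begin{equation}\label{eq:euclid}
\lim_{J\to\infty}\limsup_{n\to\infty}\E\Big\|F-\sum_{j\le J}\sum_ia_{j,i}e^\infty_{j,i}\Big\|_{\mathcal C^2(B(o,R))}=0.
\end{equation}

\subsection{Non-degeneracy}

We have $\nabla^2F(o)=H-d^{-1}F(o)\Id$ with $H$ traceless. By isotropy, $F(o)$, $\nabla F(o)$ and $H$ are independent, and $\nabla F(o)$ has covariance $d^{-1}\Id$. The matrix $H$ is a traceless GOE matrix multiplied by a constant that has a positive limit. By the explicit density of its eigenvalues, for every interval $I$,
\begin{equation}\label{eq:eig}
\P(H\text{ has an eigenvalue in }I)\lesssim|I|.
\end{equation}

We use the Kac--Rice formula in the following form \cite[Chapter 6]{AW}. Let $Z$ be a smooth Gaussian section of a vector bundle, determined by a finite-dimensional Gaussian vector $X$, with $Z(x)$ non-degenerate for every $x$. If the rank exceeds the dimension of the base, then $Z$ has almost surely no zero. If they are equal, then all zeros are almost surely non-degenerate, and for Borel $g\ge0$,
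$$\E\sum_{x:Z(x)=0}g(x,X)=\int\E\big(|\det DZ(x)|\,g(x,X)\,\big|\,Z(x)=0\big)\,p_{Z(x)}(0)\dd x,$$
where $p_{Z(x)}$ is the density of $Z(x)$.

\begin{lemma}\label{lem:two}
Let $\delta=\min(1,\dist(x,y))>0$. The covariance matrix of the vector $(F(x),\nabla F(x),F(y),\nabla F(y))$ has determinant at least $c\delta^{2d+6}$. For $r\le1\le\ell$ and $u>0$, the expected number of pairs of critical points of $F$ with values in $[-u,u]$ and with $r\le\dist\le\ell$ is at most $C|\Sp|u^2(r^{-1}+\ell^d)$.
\end{lemma}

\begin{proof}
We may assume that $x$ is closer to $y$ than to $-y$. At large distances, the first claim follows from \eqref{eq:decay}. For distances in a compact subset of $(0,\infty)$, it suffices to treat $K_\infty$. A degeneracy would give affine functions $P,P'$, not both zero, with $P(\xi)+P'(\xi)e^{i\xi\cdot(y-x)}=0$ on the unit sphere. This is impossible, because $e^{ia\cos\phi}$ is not a quotient of trigonometric polynomials when $a\ne0$.

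For small $\delta$, let $\partial_1$ be the derivative along the geodesic from $x$ to $y$, and use a parallel frame. Replace $\nabla F(y)$ and $F(y)$ by
$$\delta^{-1}\big(\nabla F(y)-\nabla F(x)\big),\qquad \delta^{-3}\Big(F(y)-F(x)-\frac\delta2\big(\partial_1F(x)+\partial_1F(y)\big)\Big).$$
This multiplies the determinant by $\delta^{-2d-6}$. As $\delta\to0$, the new vector approaches $(F,\nabla F,\partial_1\nabla F,-\partial_1^3F/12)(x)$, uniformly in $n$. That vector is uniformly non-degenerate, since the monomials $1,\xi_i,\xi_1\xi_i,\xi_1^3$ are linearly independent on the unit sphere.

If $x$ and $y$ are both critical, each Hessian determinant is at most $C\delta$ times the $d$-th power of a local $\mathcal C^3$ norm. The conditional moments of these norms grow polynomially in the standardised conditioning value, and the Gaussian density absorbs this growth. So the Kac--Rice density of pairs with prescribed values is $O(\delta^{-d-3}\delta^2)$. Integration gives the second claim.
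\end{proof}

\begin{lemma}\label{lem:crit}
The number of critical points of $F/K_z$ in $B(z,r_0)$ has moments of every order, bounded uniformly in $n$.
\end{lemma}

\begin{proof}
Let $\Phi=F/K_z$ and $j\ge1$. The vector $\nabla\Phi(x)$ has a bounded density. By the Kac--Rice formula and Markov's inequality, outside an event of probability $Ce^{-j}$ we have $\|F\|_{L^2(B(z,1))}\le e^j$, and $|\det\nabla^2\Phi|\ge e^{-j}$ at all critical points in $B(z,r_0)$. These points are then $e^{-Cj}$-separated. By \eqref{eq:taylor} and the inverse function theorem, they give distinct non-degenerate critical points of the Taylor polynomial of $\Phi$ of degree $C'j$. By B\'ezout's theorem there are at most $(C'j)^d$ of them.
\end{proof}

\subsection{Concentration}

An eigenfunction has at most a fraction $CR/\lambda$ of its $L^2$ mass in a ball of radius $R\ge1$ \cite{So}. In our normalisation, this reads
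\begin{equation}\label{eq:sogge}
\int_{B(z,R)}h^2\lesssim R\|h\|^2,\qquad h\in V.
\end{equation}
By elliptic estimates, the same bound holds for $\sum_Q\sup_Qh^2$, where $Q$ ranges over the cells meeting $B=\{\dist(\cdot,z)\le R\}$. By duality, every integrable function $m$ satisfies
\begin{equation}\label{eq:dual}
\Big\|\int_BK_x\,m(x)\dd x\Big\|^2\lesssim R\sum_{Q\cap B\ne\varnothing}\Big(\int_Q|m|\Big)^2.
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $T_o$ be a non-negative operator on $V$ which commutes with the stabiliser of $o$, and let $T_y$ be its conjugate by an isometry sending $o$ to $y$. Then, for $R\ge1$,
$$\int_{\dist(o,y)\le R}\tr(T_oT_y)\dd y\lesssim R^2(\tr T_o)^2.$$
\end{lemma}

\begin{proof}
By Schur's lemma, $T_o$ is a non-negative combination of the $E_j^o$. Also $E_j^{-y}=E_j^y$. So it suffices to show that
\begin{equation}\label{eq:ij}
\int_{B(o,R)}\tr(E_i^oE_j^y)\dd y\lesssim R^2d_id_j.
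\end{equation}
If $\max(i,j)>R$, this follows from $\tr(E_i^oE_j^y)\le\min(d_i,d_j)$ and $\max(d_i,d_j)\gtrsim R^{d-2}$.

Assume now that $j\le R$, and let $r=C_0(j+1)$ with $C_0$ a large constant. We claim that
\begin{equation}\label{eq:lower}
r\|E_j^yh\|^2\lesssim\int_{B(y,r)}h^2,\qquad h\in V.
\end{equation}
The spaces $V_j^y$ are orthogonal on each sphere around $y$, so we may take $h\in V_j^y$. The claim is clear if $r\ge\pi\lambda/2$. Otherwise, multiply the radial part of $h$ by $\sin^{(d-1)/2}(s/\lambda)$, where $s$ is the distance to $y$. The result $v(s)$ solves $v''+Pv=0$, with
$$P(s)=\frac{(n+\frac{d-1}2)^2}{\lambda^2}-\frac{(j+\frac{d-2}2)^2-\frac14}{\lambda^2\sin^2(s/\lambda)}.$$
On $[r/2,\pi\lambda/2]$, the function $P$ increases and takes values in $[1/2,2]$. So $\mathcal E=v^2+(v')^2/P$ is non-increasing there, and the integral of $v^2$ over each unit subinterval of $[r/2,r]$ is at least $c\mathcal E(r)$. Since $v^2\le\mathcal E(r)$ on $[r,\pi\lambda/2]$, we get $\int_0^{\pi\lambda/2}v^2\lesssim(\lambda/r)\int_0^rv^2$. This is \eqref{eq:lower}.

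Integrate \eqref{eq:lower} over $y\in B(o,R)$ and apply \eqref{eq:sogge}. The operator $\int_{B(o,R)}E_j^y\dd y$ has norm at most $Cr^{d-1}(R+r)\lesssim R^2d_j$, which gives \eqref{eq:ij}.
\end{proof}

\section{Topological analysis}
\label{sec:topo}

\subsection{Morse representation}\label{ss:morse}

Call $x$ a \emph{pass} of a smooth function $h$ if $h(x)=0$, $\nabla h(x)=0$, and $\nabla^2h(x)$ is non-degenerate with exactly one positive eigenvalue. Two short geodesic \emph{rays} then leave $x$ in the corresponding eigendirection, and they lie in $\{h>0\}$. For each of the two sets
\begin{equation}\label{eq:twosets}
\{h>0\}\qquad\text{and}\qquad\{h>0\}\cup\{-x\},
\end{equation}
the \emph{sides} of $x$ are the path components containing the two rays. Let $w_x(h)\in\{0,\frac12,1\}$ be the average, over the two sets, of the indicator that the sides are distinct. If $x$ is not a pass, put $w_x(h)=0$.

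When a non-degenerate critical value crosses $0$ upwards, a handle is attached to the positive set, and its index is the number of positive eigenvalues of the Hessian \cite{Mi}. So $N_+$ increases by one at a local maximum, decreases by one at a pass with distinct sides, and is otherwise unchanged. The second set in \eqref{eq:twosets} accounts for the antipodal symmetry. For even $n$, two handles appear together at $x$ and $-x$. Attaching one after the other shows that $N_+$ decreases by $w_x+w_{-x}$. For odd $n$, the points $x$ and $-x$ cannot both be passes, as $d\ge3$, and the two indicators coincide.

Let $p_u$ be the density of $(F(o),\nabla F(o))$ at $(u,0)$. Define a finite measure $\Q_x$ on $V$ by
$$\Q_x(\vp)=p_0\,\E\big(|\det\nabla^2F(x)|\,\vp(F)\,\big|\,F(x)=0,\nabla F(x)=0\big),$$
and write $\Q=\Q_o$.

\begin{definition}
A \emph{weight} is a Borel function $\vp\colon V\to[-2,2]$. Its \emph{mass} is $\Q(|\vp|)$. It has \emph{depth at most $k$} if $\vp(h)$ is determined by the values at $h$ of $k$ linear functionals, each chosen measurably in terms of the previous values. For $x\in\Sp$, we let $\vp_x(h)$ be the average of $\vp(h\circ g)$ over the isometries $g$ with $g(o)=x$.
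\end{definition}

The weight associated with the nodal count is $\omega(h)=w_o(-h)-w_o(h)$.

For $t\in(0,1)$, put $\tau=\sqrt{1-t}$ and $f=\sqrt t\,F+\tau F'$, where $F'$ is an independent copy of $F$. Let $q_x$ be the conditional density of $(f(x),\nabla f(x))$ at $0$ given $F$. For a weight $\vp$, define the following functions of $F$:
\begin{align*}
m_t^\vp(x)&=q_x\,\E\big(|\det\nabla^2f(x)|\,\vp_x(f)\,\big|\,F,\ f(x)=0,\ \nabla f(x)=0\big),\\
v_t^\vp&=\int_\Sp K_x\,m_t^\vp(x)\dd x\in V.
\end{align*}
If $\Theta$ belongs to the $j$-th Wiener chaos of $F$, then Mehler's formula gives
\begin{equation}\label{eq:chaos}
\E\big(m_t^\vp(x)\Theta\big)=t^{j/2}\Q_x(\vp_x\Theta).
\end{equation}
So the chaos expansions have the form $m_t^\vp=\sum_jt^{j/2}m^\vp_{[j]}$ and $v_t^\vp=\sum_jt^{j/2}v^\vp_{[j]}$. We write $\bar m_t^\vp$ and $\bar v_t^\vp$ for the sums over $j\ge2$. Let $N_q$ be the $q$-th chaos component of $N(F)$.

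\begin{proposition}\label{prop:rep}
We have $\nabla N_q=v^\omega_{[q-1]}$ for $q\ge1$, and $N_1=N_2=0$. In particular, $v_t^\omega=\bar v_t^\omega$ and
\begin{equation}\label{eq:var}
\E\|v_t^\omega\|^2=\sum_{q\ge3}qt^{q-1}\E N_q^2,\qquad\Var\, N(F)=\int_0^1\E\|v_t^\omega\|^2\dd t.
\end{equation}
\end{proposition}

\begin{proof}
Fix $h\in V$ and condition on $F$. Apply the Kac--Rice formula to $(x,s)\mapsto(f+sh,\nabla f+s\nabla h)(x)$. Its Jacobian at a zero is $|h(x)\det\nabla^2(f+sh)(x)|$. By Lemma \ref{lem:two}, almost surely two distinct zeros with the same $s$ are antipodal. The Hessian at a zero is traceless, so no local extremum occurs. Hence $N(f+h)-N(f)$ is the sum of $\operatorname{sign}(h(x))\,\omega_x(f+sh)$ over the zeros with $s\in[0,1]$. Taking expectations, we see that the gradient of $g\mapsto\E N(g+\tau F')$ at $g=\sqrt t\,F$ is $v_t^\omega$. By Mehler's formula, this gradient is also $\sum_qt^{(q-1)/2}\nabla N_q$.

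The functional $N$ is invariant under $O(d+1)$, which acts irreducibly on $V$. So $N_1=0$, and $N_2$ is a multiple of $\|F\|^2-\dim V$. Since $N(F)$ depends only on $F/\|F\|$, it is independent of $\|F\|$. Thus $N_2=0$. Finally, $\E\|\nabla N_q\|^2=q\,\E N_q^2$.
\end{proof}

\begin{lemma}[Moment bound]\label{lem:mom}
Fix $\eta\in(0,1)$. For every weight $\vp$ of mass $p$ and every cell $Q$,
$$\E\Big(\int_Q|m_t^\vp|\Big)^2+\E\Big(\int_Q|\bar m_t^\vp|\Big)^2\lesssim p^{1-\eta}\tau^{-1-\eta}.$$
\end{lemma}

\begin{proof}
Let $Y=\int_Q|m_t^\vp|$, so that $\E Y\lesssim p$. Let $z$ be the centre of $Q$ and $\Phi=f/K_z$. Given $F$, the Kac--Rice density of critical points of $\Phi$ at $x$ with value $0$ equals $K_z(x)m_t^1(x)$. Now $\Phi$ is the sum of the constant $\tau F'(z)$ and of a field independent of it. So this density is at most $\tau^{-1}$ times the density of all critical points of $\Phi$ at $x$. Since $f$ has the law of $F$, Lemma \ref{lem:crit} shows that $\tau Y$ has bounded moments of every order. By H\"older's inequality,
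$$\E Y^2\le(\E Y)^{1-\eta}(\E Y^{1+1/\eta})^\eta\lesssim p^{1-\eta}\tau^{-1-\eta}.$$
By \eqref{eq:chaos} and the Cauchy--Schwarz inequality, $m^\vp_{[0]}(x)$ and $m^\vp_{[1]}(x)$ have second moments $O(p)$. This gives the bound for $\bar m_t^\vp$.
\end{proof}

\subsection{Topological perturbation}

We need some regularity at $u=0$ of the density of components
$$\kappa(u)=|\Sp|^{-1}\E N_+(F-u).$$
Constants do not belong to $V$, so a change of level is not a Cameron--Martin shift. It acts as one, however, on a small set of well separated saddles. Put
$$\theta=\frac{d-1}{5d-1},\qquad\text{so that}\qquad\gamma=\frac\theta{1+\theta}.$$

\begin{proposition}\label{prop:second}
For small $u>0$,
$$|\kappa(u)+\kappa(-u)-2\kappa(0)|\lesssim u^{1+\theta}\log^C(1/u).$$
\end{proposition}

We first prove a discrete version.

\begin{lemma}\label{lem:perc}
Let $M\ge2$, and let $(\xi_i)$ be a centred Gaussian vector in which every subvector of length at most $M$ has covariance at least $\frac12\Id$. Consider a finite multigraph with edge set $\mathsf E$. Each edge $e$ has an index $i(e)$ and a threshold $a_e$, and it is open if $\xi_{i(e)}-s>a_e$. Then the expected number $\nu(s)$ of open clusters satisfies
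$$|\nu(s)+\nu(-s)-2\nu(0)|\lesssim|\mathsf E|\,(s^2\log M+M^{-1}).$$
\end{lemma}

\begin{proof}
Discard the vertices of degree $0$. For a half-edge, let $W$ be the number of half-edges, open or not, attached to the cluster of its vertex. The number of clusters is the sum of $1/W$ over all half-edges. The terms with $W>M/2$ contribute at most $4|\mathsf E|/M$. It therefore suffices to show that, for each power of two $j\le M$, the function
$$s\mapsto\E\big(W^{-1}\mathbf 1\{j/2<W\le j\}\big)$$
has a bounded second derivative.

The variable in this expectation is at most $2/j$. It is determined by an exploration of the cluster which reveals at most $j$ of the values $\xi_i-s$. Let $z$ be the vector of revealed values, and $\Gamma=\Gamma(z)$ the covariance matrix for the revealed indices. By the chain rule for conditional densities, the density $\pi_s(z)$ of the exploration is the $\mathcal N(0,\Gamma)$ density at $z+s\mathbf 1$. Hence
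$$\partial_s^2\pi_s=\big((\mathbf 1^T\Gamma^{-1}(z+s\mathbf 1))^2-\mathbf 1^T\Gamma^{-1}\mathbf 1\big)\pi_s\ge-2j\pi_s.$$
Since $\int\partial_s^2\pi_s=0$, we get $\int|\partial_s^2\pi_s|\le4j$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Let $\tau>0$ be small, $|s|\le\tau$, and let $F'$ be an independent copy of $F$. We compare $N_+(F+\tau F'-s)$ with a cluster count. Put
$$\Lambda=\log(1/\tau),\qquad\mu=\tau^{1/3}\Lambda^3,\qquad r=\tau^{1/3}\Lambda.$$
Call a critical point $e$ of $F$ a \emph{switch} if $|F(e)|\le\tau\Lambda^2$, all eigenvalues of $\nabla^2F(e)$ have modulus at least $\mu$, and $\|F\|_{\mathcal C^3(B(e,1))}\le\Lambda$. The expected number of switches is $O(\tau\Lambda^2|\Sp|)$.

Since $\Lambda r\ll\mu$, at distance $\varrho\le5r$ from a switch we have $|\nabla F|\ge\mu\varrho/2$. In particular, the balls $B(e,2r)$ are disjoint. Let $\psi_e$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $B(e,r)$, supported in $B(e,2r)$, and with $|\nabla\psi_e|\lesssim1/r$. Suppose that $\|g\|_{\mathcal C^2(B(e,2r))}\le2\tau\Lambda^2$. As $\mu r^2\gg\tau\Lambda^2$, for every $a\in[0,1]$ the function $F+(\psi_e+a(1-\psi_e))g$ has exactly one critical point in $B(e,2r)$. This point lies in $B(e,r)$, is non-degenerate with the index of $e$, and has the value
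\begin{equation}\label{eq:value}
F(e)+g(e)+O(\tau^2\Lambda^4/\mu).
\end{equation}

\smallskip\noindent{\bf Step 1: removing the perturbation away from the switches.}
Let $g=\tau F'-s$. Call a switch \emph{tame} if $\|F'\|_{\mathcal C^3(B(e,1))}\le\Lambda$, and let $\psi$ be the sum of $\psi_e$ over the tame switches. Consider the homotopy $F+(\psi+a(1-\psi))g$, $a\in[0,1]$. In the ball $B(e,2r)$ of a tame switch, the critical value does not depend on $a$ and is almost surely non-zero. So $|N_+(F+g)-N_+(F+\psi g)|$ is at most the number of pairs $(x,a)$, with $x$ outside these balls, such that $F+ag$ and its gradient vanish at $x$.

At such a pair, either $F$ or $F'$ has $\mathcal C^3$ norm larger than $\Lambda$ on $B(x,2)$, or $\nabla^2(F+ag)(x)$ has an eigenvalue of modulus less than $2\mu$. Otherwise the inverse function theorem would give a tame switch within distance $C\tau\Lambda/\mu<r$ of $x$. The Jacobian in the Kac--Rice formula is $|g(x)\det\nabla^2(F+ag)(x)|$. The first alternative contributes $O(e^{-c\Lambda^2})$ per unit volume. When only the second holds, the Jacobian is $O(\tau\mu\Lambda^d)$, and by \eqref{eq:eig} this has conditional probability $O(\mu)$. The expected error in this step is therefore $O(\tau^{5/3}\Lambda^C|\Sp|)$.

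\smallskip\noindent{\bf Step 2: reduction to signs.}
For each switch, let $\epsilon_e$ be the sign of $F(e)+\tau F'(e)-s$. One switch at a time, deform the coefficient of $\psi_e$ linearly into the constant $2\epsilon_e\tau\Lambda^2$. It starts from $g$ if $e$ is tame, and from $0$ otherwise. The critical value near $e$ moves monotonically and ends with the sign $\epsilon_e$. So $N_+$ changes by at most one. By \eqref{eq:value}, it does not change if $e$ is tame and $|F(e)+g(e)|>C\tau^2\Lambda^4/\mu$. Given $F$, this fails with probability $O(\tau\Lambda^4/\mu)$. The expected error is again $O(\tau^{5/3}\Lambda^C|\Sp|)$.

\smallskip\noindent{\bf Step 3: the graph.}
We are left with $N_+(F+2\tau\Lambda^2\sum_e\epsilon_e\psi_e)$. Define a multigraph that depends only on $F$. Its vertices are the components of $\{F-2\tau\Lambda^2\sum_e\psi_e>0\}$. Its edges are the switches whose Hessian has exactly one positive eigenvalue. Such an edge $e$ joins the components containing the two points at distance $r$ from $e$ in the positive eigendirection. These points do lie in the set, because $\mu r^2\gg\tau\Lambda^2$.

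No switch is a local extremum, since $|\tr\nabla^2F(e)|=|F(e)|<\mu$. Changing $\epsilon_e$ from $-1$ to $1$ attaches one handle. This handle joins the two ends of $e$ if $e$ is an edge, and does not affect the components otherwise. So our count is the number of clusters when the edges with $\epsilon_e=1$ are open.

\smallskip\noindent{\bf Step 4: separation.}
Let $M\ge2$ and $\ell^d=C_1M^{(d+1)/(d-1)}$. Delete every edge $e$ for which there is a switch $e'$ with $0<\dist(e,e')\le\ell$. Each deletion changes the cluster count by at most one. By Lemma \ref{lem:two}, the expected error is $O(\tau^2\Lambda^4(r^{-1}+\ell^d)|\Sp|)$.

Two antipodal edges occur only for even $n$, and then they share the variable $F'(e)$. Distinct remaining variables sit at $\ell$-separated points. For any $M$ of them, \eqref{eq:decay} bounds the off-diagonal row sums of the covariance matrix by
$$C\sum_{i\le M}(\ell i^{1/d})^{-(d-1)/2}\lesssim\ell^{-(d-1)/2}M^{(d+1)/(2d)}.$$
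This is at most $1/2$ if $C_1$ is large. So Lemma \ref{lem:perc} applies given $F$, with the shift $s/\tau$.

\smallskip
The field $F+\tau F'$ has the law of $\sqrt{1+\tau^2}\,F$. Taking $s=0$ and $s=\pm u\sqrt{1+\tau^2}$, we obtain for $u\le\tau/2$,
$$|\kappa(u)+\kappa(-u)-2\kappa(0)|\lesssim\Lambda^C\Big(\frac{u^2\log M}\tau+\frac\tau M+\tau^2M^{\frac{d+1}{d-1}}+\tau^{5/3}\Big).$$
Choose $M=\tau^{-(d-1)/(2d)}$. The last three terms are then $O(\tau^{(3d-1)/(2d)})$. The choice $\tau=u^{4d/(5d-1)}$ completes the proof.
\end{proof}

\subsection{Topological lemma}

We now show that pivotality is nearly a weight of small depth.

\begin{lemma}\label{lem:topo}
For each $k\ge2$ there is a weight $\vp_k^+$ with values in $[0,1]$ and depth at most $Ck\log^dk$, which vanishes unless $H$ has exactly one positive eigenvalue, and such that
$$\Q(|\vp_k^+-w_o|)\lesssim k^{-\gamma}\log^Ck.$$
Moreover, there are $J(k)$ and $n(k)$ such that, for $n\ge n(k)$, the weight $\vp_k^+$ is a function of $(a_{j,i})_{j\le J(k)}$ which does not depend on $n$.
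\end{lemma}

The proof uses a coupling of the conditioned fields at different levels. Let $G$ be the field $F$ conditioned on $F(o)=0$ and $\nabla F(o)=0$. Conditioned on $F(o)=u$ and $\nabla F(o)=0$, the field $F-u$ has the law of
$$G_u=G-u(1-K_o).$$
This function is non-increasing in $u$. Its Hessian at $o$ is $H-(u/d)\Id$, whose eigenvectors do not depend on $u$. Hence
\begin{equation}\label{eq:mono}
w_o(G_u)\le w_o(G_{u'})\qquad\text{if $u<u'$ and $o$ is a pass of $G_{u'}$.}
\end{equation}
By the Kac--Rice formula, as the level decreases, components of $\{F>u\}$ merge with the intensity
$$I(u)=p_u\,\E\big(|\det\nabla^2G_u(o)|\,w_o(G_u)\big)$$
per unit volume and unit level. They are born at local maxima. These have intensity $O(|u|^d)$, because the Hessian has trace $-u$. So $\kappa$ is absolutely continuous, with $\kappa'(u)=I(u)+O(|u|^d)$.

\begin{proof}[Proof of Lemma \ref{lem:topo}]
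We may assume that $k$ is large. Let $\e=k^{-1/(1+\theta)}$, so that $\e^\theta=(k\e)^{-1}=k^{-\gamma}$. Let $\Omega$ be the event that all eigenvalues of $H$ have modulus larger than $4\e$. Then $\Q(\Omega^c)\lesssim\e$. By \eqref{eq:mono}, the function $\tilde I(u)=\Q(\mathbf 1_\Omega\, w_o(G_u))$ is non-decreasing on $[-4\e,4\e]$. On this interval, $I=\tilde I+O(\e)$.

\smallskip\noindent{\bf Step 1: changing the level.}
We have
\begin{align*}
\kappa(4\e)+\kappa(-4\e)-2\kappa(0)&=\int_0^{4\e}\big(\tilde I(u)-\tilde I(-u)\big)\dd u+O(\e^2)\\
&\ge2\e\big(\tilde I(2\e)-\tilde I(0)\big)-C\e^2.
\end{align*}
So Proposition \ref{prop:second} gives
\begin{equation}\label{eq:s1}
\Q\big(\mathbf 1_\Omega\,(w_o(G_{2\e})-w_o(G))\big)\lesssim\e^\theta\log^Ck.
\end{equation}

\smallskip\noindent{\bf Step 2: large components rarely merge.}
Call a set \emph{large} if its $1$-neighbourhood has volume at least $k$. Define $w^k_x$ like $w_x$, with the added requirement that at least one side is not large.

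For each cell $Q$, mark the local maxima of the restriction of $F$ to $\overline Q$. By the Kac--Rice formula on $Q$ and $\partial Q$, the total number $\mathsf m$ of marks has mean $O(|\Sp|)$. A component of $\{F>u\}$ contains a mark of every cell that it meets. So a large component contains at least $ck$ marks. As $u$ decreases, the large components form a tree. Its leaves are disjoint sets, so it has at most $\mathsf m/(ck)$ leaves, and fewer branchings. Therefore,
$$\int_\R p_u\,\E\big(|\det\nabla^2G_u(o)|\,(w_o-w_o^k)(G_u)\big)\dd u\lesssim\frac1k.$$
In particular, there is $u_*\in[0,\e]$ such that
\begin{equation}\label{eq:s2}
\Q\big(\mathbf 1_\Omega\,(w_o-w_o^k)(G_{u_*})\big)\lesssim(k\e)^{-1}+\e.
\end{equation}

\smallskip\noindent{\bf Step 3: the exploration.}
Choose cells so that $o$ and $-o$ are centres, and all other cells are at distance at least $r_0/2$ from these two points. To \emph{reveal} a cell $Q$ is to compute the Taylor polynomial $P_Q$ of $G_{3\e/2}$ of degree $\lceil C_2\log k\rceil$ at its centre. This takes $O(\log^dk)$ linear functionals. Let $A$ be the union of the sets $\{x\in Q:P_Q(x)>0\}$ over the cells revealed so far.

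Put $\vp_k^+=0$ unless $\Omega$ holds and $H$ has exactly one positive eigenvalue. In that case, reveal the cell at $o$ and choose one of the two rays. As long as the path component of this ray in $A$ meets an unrevealed cell, reveal the first such cell, but give up after $C_3k$ cells. The exploration \emph{succeeds} if it stops before giving up and the component does not contain the other ray. Run it from both rays, and record $1$ if at least one run succeeds, and $0$ otherwise. Do the same with $A\cup\{-o\}$ in place of $A$. Let $\vp_k^+$ be the average of the two records. Its depth is $O(k\log^dk)$.

We choose $C_3$ so that a set which is not large meets fewer than $C_3k$ cells. Only $O(k^d)$ cells can ever be reached. So, by \eqref{eq:taylor} and \eqref{eq:1-K}, for $C_2$ large and outside a set of $\Q$-measure $O(1/k)$, all these cells satisfy
\begin{equation}\label{eq:sandwich}
G_{2\e}\le P_Q\le G_\e\qquad\text{on }Q.
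\end{equation}
In the cells at $\pm o$, we use here that the Taylor remainder vanishes to second order at the centre.

Assume $\Omega$ and \eqref{eq:sandwich}. The component found by a successful run contains the corresponding side for $G_{2\e}$. Hence $\vp_k^+\le w_o(G_{2\e})$. Conversely, every run stays inside the corresponding side for $G_{u_*}$. If that side is not large and differs from the other one, the run succeeds. Hence $\vp_k^+\ge w_o^k(G_{u_*})$. With \eqref{eq:mono}, this gives
$$|\vp_k^+-w_o(G)|\le\big(w_o(G_{2\e})-w_o(G)\big)+(w_o-w_o^k)(G_{u_*}).$$
The estimate of the lemma follows from \eqref{eq:s1} and \eqref{eq:s2}.

\smallskip\noindent{\bf Step 4: large $n$.}
For $n\ge n(k)$, run the same exploration in normal coordinates at $o$, with fixed Euclidean cells, on the function
$$\sum_{2\le j\le J(k)}\sum_ia_{j,i}e_{j,i}^\infty-\tfrac32\e(1-K_\infty).$$
This function and $G_{3\e/2}$ both vanish to second order at $o$. By \eqref{eq:euclid}, for $J(k)$ and $n(k)$ large they are within $c\e$ of each other in $\mathcal C^2(B(o,Ck))$, outside a set of $\Q$-measure $1/k$. The bound \eqref{eq:taylor} also holds for Euclidean waves, so \eqref{eq:sandwich} remains valid. Finally, $H$ is a convergent constant times a fixed linear function of $(a_{2,i})_i$. Replacing that constant by its limit in the definition of $\vp_k^+$ changes $\Omega$ by a set of measure $O(\e)$. The resulting weight does not depend on $n$.
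\end{proof}

The same coupling shows that pivotal points have positive intensity.

\begin{lemma}\label{lem:pos}
We have $\Q(w_o)\ge c$.
\end{lemma}

\begin{proof}
All components of $\{F>0\}$ merge into one as the level decreases. By \eqref{eq:mean}, this gives $\int_{-\infty}^0I(u)\dd u\ge c$. Let $u<0$ and suppose that $o$ is a pass of $G_u$. Then $H$ has at most one positive eigenvalue. It has at least one, being traceless and almost surely invertible. So $w_o(G_u)\le w_o(G)$ by \eqref{eq:mono}. The Cauchy--Schwarz inequality now gives $\P(w_o(G)>0)\ge c$. We conclude by \eqref{eq:eig}.
\end{proof}

\section{Proof of the CLT, Theorem \ref{thm:main}}
\label{sec:clt}

From now on $d\ge30$. Let $\vp_k(h)=\vp_k^+(-h)-\vp_k^+(h)$. This is an odd weight which approximates $\omega$. We need the following estimate, whose proof is deferred to Section \ref{sec:dec}.

\begin{lemma}[Spatial decorrelation]\label{lem:dec}
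There is a constant $\rho_0$ such that, for every weight $\vp$ of depth at most $k$, with $k\ge1$, every $t\in(0,1)$ and every $\rho\ge\rho_0$,
$$\iint_{\dist(x,y)>\rho}b(x,y)\,\big|\E\,\bar m_t^\vp(x)\bar m_t^\vp(y)\big|\dd x\dd y\lesssim|\Sp|\,k^2\rho^{-(d-5)/2}.$$
\end{lemma}

\begin{proposition}[Stabilisation]\label{prop:stab}
There is $\eta_0>0$ such that, for each fixed $\eta\in(0,1)$ and all $k\ge2$ and $t\in(0,1)$,
$$\E\|v_t^\omega\|^2\lesssim|\Sp|\,\tau^{-1-\eta},\qquad
\E\|v_t^\omega-\bar v_t^{\vp_k}\|^2\lesssim|\Sp|\,k^{-\eta_0}\tau^{-1-\eta}.$$
\end{proposition}

\begin{proof}
Let $\vp$ be a weight of mass $p$ and depth at most $l$. Write $\bar m=\bar m_t^\vp$, so that
$$\|\bar v_t^\vp\|^2=\iint K(x,y)\,\bar m(x)\bar m(y)\dd x\dd y.$$
For $\rho\ge\rho_0$, let $B_z=\{\dist(\cdot,z)\le\rho\}$ and $B'_z=\{\dist(\cdot,z)\le2\rho\}$, and put
$$\chi(x,y)=\frac1{|B_o|}\int\mathbf 1_{B_z}(x)\mathbf 1_{B'_z}(y)\dd z.$$
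Then $0\le\chi\le1$, and $\chi=1$ when $\dist(x,y)\le\rho$. The contribution of $(1-\chi)K$ is bounded by Lemma \ref{lem:dec}. The contribution of $\chi K$ equals
$$\frac1{|B_o|}\int\Big\langle\int_{B_z}K_x\bar m(x)\dd x,\int_{B'_z}K_y\bar m(y)\dd y\Big\rangle\dd z,$$
and we bound it by \eqref{eq:dual} and Lemma \ref{lem:mom}. Altogether,
\begin{equation}\label{eq:nearfar}
\E\|\bar v_t^\vp\|^2\lesssim|\Sp|\big(\rho\,p^{1-\eta}\tau^{-1-\eta}+l^2\rho^{-(d-5)/2}\big).
\end{equation}

By \eqref{eq:gamma}, the inequality $(d-5)\gamma>4$ reads $d^2-30d+13>0$, which is true. Fix $\alpha$ with $4/(d-5)<\alpha<\gamma$. Apply \eqref{eq:nearfar} to $\vp_{2k}-\vp_k$, with $\rho=\rho_0k^\alpha$. We may assume that $\eta$ is small. By Lemma \ref{lem:topo}, the bound is then $O(|\Sp|k^{-\eta_0}\tau^{-1-\eta})$, with $\eta_0>0$ depending only on $d$.

For fixed $n$ and $t$, Lemma \ref{lem:mom} shows that $\bar v_t^{\vp_k}\to\bar v_t^\omega$ in $L^2$ as $k\to\infty$. Also $\bar v_t^\omega=v_t^\omega$ by Proposition \ref{prop:rep}. Summing over $k,2k,4k,\dots$ proves the second estimate. The first one follows from it and from \eqref{eq:nearfar} for $\vp_2$.
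\end{proof}

With \eqref{eq:var}, this already gives $\Var\, N(F)\lesssim|\Sp|$.

\subsection{Variance asymptotics and asymptotic normality}

Let $\delta$ be the Gaussian divergence. If $v$ is a $V$-valued element of the $(q-1)$-th chaos, then $\E\,\delta(v)^2\le q\,\E\|v\|^2$. We have $N_q=q^{-1}\delta(v^\omega_{[q-1]})$, and we set
$$N_q^k=q^{-1}\delta\big(v^{\vp_k}_{[q-1]}\big).$$
By Proposition \ref{prop:stab},
$$\sum_{q\ge3}\E(N_q-N_q^k)^2\le\int_0^1\E\|v_t^\omega-\bar v_t^{\vp_k}\|^2\dd t\lesssim|\Sp|\,k^{-\eta_0}.$$
Using also \eqref{eq:var}, for $L\ge2$,
$$\sum_{q>L}\E N_q^2\lesssim\int_{1-1/L}^1\E\|v_t^\omega\|^2\dd t\lesssim|\Sp|\,L^{-1/4}.$$
Both bounds are uniform in $n$. Since $\vp_k$ is odd, $N_q^k=0$ for odd $q$. So it suffices to show that, for fixed $k$, any finite family of the variables $|\Sp|^{-1/2}N_q^k$, with $q\ge4$ even, has convergent variances and a joint Gaussian limit.

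Let $n\ge n(k)$, and let $U_x=\bigoplus_{j\le J(k)}V_j^x$. By \eqref{eq:chaos} and Lemma \ref{lem:topo}, $m^{\vp_k}_{[q-1]}(o)$ is a polynomial in $(a_{j,i})_{j\le J(k)}$ with convergent coefficients. Hence
$$N_q^k=\int_\Sp\Psi_x\dd x,\qquad\Psi_x=q^{-1}\delta\big(K_x\,m^{\vp_k}_{[q-1]}(x)\big),$$
where $\Psi_x$ belongs to the $q$-th chaos and has a kernel in $U_x^{\otimes q}$. The coordinates of this kernel converge as $n\to\infty$. By \eqref{eq:decay}, the scalar product of unit vectors of $U_x$ and $U_y$ is $O(b(x,y))$. So $|\E\Psi_x\Psi_y|\lesssim b(x,y)^q$.

The convergence of $K$ shows that $\E\Psi_o\Psi_y$ converges for each fixed $y$ in normal coordinates at $o$. As $q$ is even, $\Psi_{-y}=\Psi_y$ for both parities of $n$. Since $q(d-1)/2>d$, dominated convergence shows that $|\Sp|^{-1}\Var\, N_q^k=\int\E\Psi_o\Psi_y\dd y$ has a limit.

For $1\le r\le q/2$, the contractions of orders $r$ and $q-r$ of the kernel of $N_q^k$ have squared norm at most a constant times
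$$\int_{\Sp^4}b(x,y)^r\,b(x',y')^r\,b(x,x')^{q-r}\,b(y,y')^{q-r}.$$
Bound the second factor by $1$, and use $\int b(o,y)\dd y\lesssim n^{(d+1)/2}$ and $\int b(o,y)^2\dd y\lesssim n$. The integral is $O(|\Sp|\,n^{(d+5)/2})=o(|\Sp|^2)$. The fourth moment theorem and its multivariate version \cite[Theorems 5.2.7 and 6.2.3]{NP} give the joint Gaussian limit. This proves Theorem \ref{thm:main} with some $\sigma_d\in[0,\infty)$.

\subsection{Positivity of variance}

We show that, for all sufficiently small $\tau$ and uniformly in $n$,
\begin{equation}\label{eq:goal}
\E\|v_t^\omega\|^2\gtrsim|\Sp|\,\tau^{-1}\Lambda^{-d-1},\qquad\text{where }\Lambda=\log(1/\tau).
\end{equation}
By \eqref{eq:var}, this implies $\sigma_d>0$. The idea is that the variance created by a very small noise comes mainly from individual saddles.

Let $a=1/(20d)$, $k=\lceil\tau^{-a}\rceil$, $\rho=k^5$ and $\e=\tau^a$. By Proposition \ref{prop:stab} with $\eta<a\eta_0$, it suffices to prove \eqref{eq:goal} with $\bar v_t^{\vp_k}$ in place of $v_t^\omega$. Write $m=m_t^{\vp_k}=m^--m^+$, where $m^\pm\ge0$ corresponds to the weight $h\mapsto\vp_k^+(\pm h)$.

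\smallskip\noindent{\bf Pairs at distance more than $\e$.}
In $\iint K(x,y)\,\E\bar m(x)\bar m(y)$, the pairs with $\dist>\rho$ contribute $O(|\Sp|)$ by Lemma \ref{lem:dec}. On the other pairs, replacing $\bar m$ by $m$ costs $O(\rho^d|\Sp|)$.

Next, $\E\, m_t^1(x)m_t^1(y)$ is the Kac--Rice density for zero-level critical points, at $x$ and at $y$, of two copies of $F$ with correlation $t$. The covariance matrix of their $1$-jets is a convex combination of the matrix in Lemma \ref{lem:two} and its block-diagonal part. By log-concavity of the determinant, this density is $O(\e^{-d-3})$ when $\dist(x,y)>\e$.

We have $\rho^d\e^{-d-3}\lesssim\tau^{-1/2}$. Moreover, $m(-y)=(-1)^nm(y)$, because $\vp_k$ is odd. It follows that
\begin{equation}\label{eq:diag}
\E\|\bar v_t^{\vp_k}\|^2=2\int_\Sp\int_{B(x,\e)}K(x,y)\,\E\, m(x)m(y)\dd y\dd x+O(\tau^{-1/2}|\Sp|).
\end{equation}
In this integral, $1/2\le K\le1$.

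\smallskip\noindent{\bf Nearby pairs of opposite signs.}
Put $g=\sqrt t\,F$. Under the conditioning that defines $m_t^\vp(x)$, the matrix $\nabla^2f(x)$ is the traceless part of $\nabla^2g(x)$ plus an independent copy of $\tau H$. In particular,
\begin{equation}\label{eq:pt}
m_t^1(x)\lesssim\tau^{-d-1}(1+|\nabla^2g(x)|)^d\exp\Big(-\frac{g(x)^2+|\nabla g(x)|^2}{2\tau^2}\Big).
\end{equation}
Hence the events on which a local $\mathcal C^3$ norm of $F$, or the norm of the copy of $H$, exceeds $\Lambda$ contribute less than any power of $\tau$ to the expectations below.

Outside these events, the Hessians occurring in $m^+(x)$ and $m^-(y)$ differ by $O(\e\Lambda)$ when $y\in B(x,\e)$. Their indices are different, so both have an eigenvalue of modulus at most $\sqrt\e$. The indicator of this property is a weight of mass $O(\sqrt\e)$. By Lemma \ref{lem:mom} with a small $\eta$, the terms $m^\pm(x)m^\mp(y)$ contribute $O(\tau^{-1+a/4}|\Sp|)$ to \eqref{eq:diag}.

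\smallskip\noindent{\bf Nearby pairs of equal signs.}
These terms are non-negative. Partition $\Sp$ into sets $P$ of diameter less than $\e$ and volume of order $\e^d$. By Lemmas \ref{lem:topo} and \ref{lem:pos}, $\E\int_Pm^+\gtrsim\e^d$.

Let $\Omega_P$ be the event that the $\mathcal C^3$ norm of $F$ on the $1$-neighbourhood of $P$ is at most $\Lambda$, and that $|g|+|\nabla g|\le\tau\Lambda$ somewhere in $P$. By \eqref{eq:pt}, we still have $\E(\mathbf 1_{\Omega_P}\int_Pm^+)\gtrsim\e^d$. On $\Omega_P$, the bound $|g|+|\nabla g|\lesssim\tau\Lambda$ holds on a ball of radius $\tau$ centred in $P$. So Markov's inequality gives $\P(\Omega_P)\lesssim(\e/\tau)^d(\tau\Lambda)^{d+1}$. By the Cauchy--Schwarz inequality,
$$\E\Big(\int_Pm^+\Big)^2\gtrsim\e^d\tau^{-1}\Lambda^{-d-1}.$$
The sum over $P$ dominates all the error terms when $\tau$ is small. This proves \eqref{eq:goal}. \qed

\section{Proof of the spatial decorrelation, Lemma \ref{lem:dec}}
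\label{sec:dec}

The proof is a first-order expansion of the likelihood ratio of two explorations. A one-sided bound on the remainder is enough, because its total integral is known.

We let the exploration that determines $\vp$ begin with the value and the gradient at $o$, followed by the Hessian. This increases $k$ by a constant. By orthonormalising and padding, we may assume that it computes
$$z_i=\langle h,q_i\rangle,\qquad 1\le i\le k\le\dim V,$$
where the $q_i\in V$ are orthonormal and $q_i$ is a function of $z_1,\dots,z_{i-1}$. Let $\Pi$ be the projection on the span of the $q_i$, and put
$$Y=\Pi h=\sum_iz_iq_i,\qquad S=\Pi+Y\otimes Y.$$
For $h=F$, the $z_i$ are independent standard Gaussians, and the conditional mean of $h$ given $z$ is $Y$. Under $\Q$, the first $d+1$ coordinates are set to $0$, and the law of the others is weighted by $p_0|\det H|$, which is a function of $z$. The conditional mean of $h$ is still $Y$, and $\Q(\tr S)\lesssim k$.

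At a point $x$, we transport the exploration by a uniformly chosen isometry sending $o$ to $x$. We include this extra randomness in $\Q_x$. The operators $T_x=\Q_x(S)$ then satisfy the assumptions of Lemma \ref{lem:overlap}, and $\tr T_x\lesssim k$. We claim that, for $\dist(x,y)\ge\rho_0$,
\begin{equation}\label{eq:cov}
\big|\E\,\bar m_t^\vp(x)\bar m_t^\vp(y)\big|\lesssim\tr(T_xT_y)+b(x,y)^2.
\end{equation}

Consider two copies of $F$ with correlation $t$. Explore the first at $x$ and the second at $y$, and mark the quantities for the second with a prime. Given the two sequences of answers, put
$$A=(\langle q_i,q'_j\rangle)_{i,j\le k},\qquad B=t\begin{pmatrix}0&A\\A^T&0\end{pmatrix},\qquad\zeta=(z,z'),\qquad Z=z^TAz'=\langle Y,Y'\rangle.$$
Each query is determined by the earlier answers. So the conditional law of each answer is the same as if all the queries had been fixed in advance. By the chain rule, the joint density of the answers is the $\mathcal N(0,\Id+B)$ density at $\zeta$, where $B=B(\zeta)$. Its ratio to the density for independent copies is
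$$L=\det(\Id+B)^{-1/2}\exp\Big(\tfrac12|\zeta|^2-\tfrac12\zeta^T(\Id+B)^{-1}\zeta\Big).$$
In the chain rule we may put the two $1$-jets first. So the formula remains valid when they are fixed to $0$.

Write $\Q_{x,y}=\Q_x\otimes\Q_y$. We have shown that $\E\, m_t^\vp(x)m_t^\vp(y)=\Q_{x,y}(\vp\vp'L)$. By \eqref{eq:chaos}, $m^\vp_{[0]}(x)=\Q_x(\vp)$ and $m^\vp_{[1]}(x)=\langle F,\Q_x(\vp Y)\rangle$. Therefore,
\begin{equation}\label{eq:rem}
\E\,\bar m_t^\vp(x)\bar m_t^\vp(y)=\Q_{x,y}\big(\vp\vp'\,(L-1-tZ)\big).
\end{equation}

Next, observe that
$$\tr(SS')=\|A\|_{\rm HS}^2+|Az'|^2+|A^Tz|^2+Z^2.$$
We show that, pointwise,
\begin{equation}\label{eq:onesided}
L-1-tZ\ge-6\tr(SS').
\end{equation}
Suppose first that $\|A\|\le1/2$. We have $\det(\Id+B)=\det(\Id-t^2A^TA)\le1$ and $(\Id+B)^{-1}=\Id-B+B(\Id+B)^{-1}B$. So
$$L-1\ge\log L\ge\tfrac12\zeta^TB\zeta-|B\zeta|^2\ge tZ-|Az'|^2-|A^Tz|^2.$$
If instead $\|A\|>1/2$, then $L-1-tZ\ge-\frac32-\frac12Z^2\ge-6\|A\|^2_{\rm HS}-Z^2$. This proves \eqref{eq:onesided}. Consequently,
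$$\Q_{x,y}(|L-1-tZ|)\le\Q_{x,y}(L-1-tZ)+12\tr(T_xT_y).$$

By \eqref{eq:rem} for the constant weight $1$, the first term on the right equals $\E\,\bar m_t^1(x)\bar m_t^1(y)$. It does not depend on the exploration. So we may compute it with the exploration that reveals only the value, the gradient and the Hessian. Then $A$ has a fixed size, does not depend on $\zeta$, and has entries $O(b(x,y))$ by \eqref{eq:decay}. The Gaussian integral $\Q_{x,y}(L)$ is a smooth function of $tA$ near $0$, uniformly in $n$. Its first-order Taylor polynomial is $\Q_{x,y}(1+tZ)$. So the term in question is $O(b(x,y)^2)$ if $\rho_0$ is large. Together with \eqref{eq:rem}, this proves \eqref{eq:cov}.

Finally, fix $x$ and $R\ge\rho_0$. By Lemma \ref{lem:overlap}, the integral of the right-hand side of \eqref{eq:cov} over $\{y:R<\dist(x,y)\le2R\}$ is $O(k^2R^2)$. On this set, $b(x,y)\le R^{-(d-1)/2}$. Summing over $R=\rho,2\rho,4\rho,\dots$ and integrating over $x$ completes the proof. \qed

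\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten, and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}, 111:505--531, 1987.

\bibitem{AW} J.-M. Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem{BMMmon} D.~Beliaev, M.~McAuley, and S.~Muirhead. Smoothness and monotonicity of the excursion set density of planar Gaussian fields. \emph{Electron. J. Probab.}, 25, 2020.

\bibitem{BMMlow} D.~Beliaev, M.~McAuley, and S.~Muirhead. Fluctuations of the number of excursion sets of planar Gaussian fields. arXiv:1908.10708.

\bibitem{BMMclt} D.~Beliaev, M.~McAuley, and S.~Muirhead. A central limit theorem for the number of excursion set components of Gaussian fields. arXiv:2205.09085.

\bibitem{BMMcov} D.~Beliaev, M.~McAuley, and S.~Muirhead. A covariance formula for the number of excursion set components of Gaussian fields and applications. arXiv:2303.07823.

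\bibitem{Berry} M.~V. Berry. Statistics of nodal lines and points in chaotic quantum billiards: perimeter corrections, fluctuations, curvature. \emph{J. Phys. A}, 35:3025--3038, 2002.

\bibitem{BS} E.~Bogomolny and C.~Schmit. Percolation model for nodal domains of chaotic wave functions. \emph{Phys. Rev. Lett.}, 88:114102, 2002.

\bibitem{DM} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields}, 185, 2023.

\bibitem{GMPPS} L.~Gass, D.~Marinucci, G.~Peccati, F.~Pistolato, and M.~Stecconi. Universal cancellations in uniform random waves. Preprint, 2025.

\bibitem{HLR} C.~Hirsch and R.~Lachi\`eze-Rey. Functional central limit theorem for topological functionals of Gaussian critical points. arXiv preprint, 2024.

\bibitem{MRW} D.~Marinucci, M.~Rossi, and I.~Wigman. The asymptotic equivalence of the sample trispectrum and the nodal length for random spherical harmonics. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56, 2020.

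\bibitem{McA} M.~McAuley. Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association. arXiv:2601.04002.

\bibitem{MM} M.~McAuley and S.~Muirhead. Limit theorems for the number of sign and level-set clusters of the Gaussian free field. arXiv:2501.14707.

\bibitem{Mi} J.~Milnor. \emph{Morse Theory}. Princeton University Press, 1963.

\bibitem{NS09} F.~Nazarov and M.~Sodin. On the number of nodal domains of random spherical harmonics. \emph{Amer. J. Math.}, 131:1337--1357, 2009.

\bibitem{NS16} F.~Nazarov and M.~Sodin. Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. \emph{Zh. Mat. Fiz. Anal. Geom.}, 12:205--278, 2016.

\bibitem{NS20} F.~Nazarov and M.~Sodin. Fluctuations in the number of nodal domains. arXiv:2006.07730.

\bibitem{NP} I.~Nourdin and G.~Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

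\bibitem{SS} O.~Schramm and J.~E. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.}, 171:619--672, 2010.

\bibitem{So} C.~D. Sogge. Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere. \emph{Adv. Math.}, 289:384--396, 2016.

\bibitem{Sz} G.~Szeg\H{o}. \emph{Orthogonal Polynomials}. American Mathematical Society, fourth edition, 1975.

\end{thebibliography}

\end{document}
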